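\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\Delta}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Blowup for Biharmonic NLS without Radial Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

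\begin{abstract}
We study the focusing biharmonic NLS
$$
i \pt_t u = \DD^2 u - \mu \DD u - |u|^{2\sigma} u \quad \mbox{on $\R^d$},
$$
for which Boulenger and Lenzmann proved mass-supercritical blowup under the assumptions that the data are radial and $\sigma \leq 4$. For $d \geq 1$ and $\sigma > 14/(3d)$, up to and including the energy-critical power, we prove finite-time blowup without any symmetry. When $\mu \geq 0$, it suffices that $u_0 \in H^2$ has negative energy and $|x|^{2/3} u_0 \in L^2$. For radial data in $H^2$, we remove the restriction $\sigma \leq 4$.

We also show that the non-radial result does not extend to all mass-supercritical powers. For $d=2$, $\mu = 0$ and all $\sigma \geq 2$ close to $2$, there exist exponentially localized traveling waves with negative energy.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is concerned with singularity formation for the focusing biharmonic NLS
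\be \label{eq:bNLS}
i \pt_t u = \DD^2 u - \mu \DD u - |u|^{2\sigma} u, \qquad u(0) = u_0 \in H^2(\R^d),
\ee
where $d \geq 1$, $\mu \in \R$, $\sigma > 0$, and $\sigma \leq \frac{4}{d-4}$ if $d \geq 5$. For the origin of the model and its early analysis, see \cite{KS,FIP}. The flow preserves the mass $M[u] = \|u\|_{L^2}^2$ and the energy
$$
E[u] = \frac12 \|\DD u\|_{L^2}^2 + \frac{\mu}{2} \|\nabla u\|_{L^2}^2 - \frac{1}{2\sigma+2} \|u\|_{L^{2\sigma+2}}^{2\sigma+2}.
$$
We put
$$
s_c = \frac d2 - \frac2\sigma, \qquad \delta = d\sigma - 4, \qquad \mu_- = \max\{-\mu, 0\}.
$$
The problem is mass-supercritical if $\delta > 0$ and energy-critical if $s_c = 2$. By the local theory (see \cite{Pa} and \cite[Section 1]{BL}), it has a unique maximal solution $u \in C([0,T); H^2)$. We say that $u$ \emph{blows up in finite time} if $T < \infty$. In that case $\|\DD u(t)\|_{L^2} \to \infty$ as $t \uparrow T$ if $s_c < 2$, and the $L^{2(d+4)/(d-4)}_{t,x}$-norm of $u$ is infinite if $s_c = 2$.

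For the classical NLS, Glassey's variance argument \cite{Gl} gives blowup for all sufficiently localized data of negative energy. This argument is unavailable for \eqref{eq:bNLS}, because the mass current is not a multiple of the momentum density. Boulenger and Lenzmann \cite{BL} used a localized virial in the spirit of Ogawa and Tsutsumi \cite{OT} instead. They proved finite-time blowup for \emph{radial} data when $d \geq 2$, $0 < s_c \leq 2$ and $\sigma \leq 4$, and they posed the non-radial case as an open problem.

Their energy criteria were refined in \cite{BCGJ,Di,FZ}, still for radial data and $\sigma \leq 4$. L.~Dinh \cite{LD} recently settled the radial mass-critical case with $\mu = 0$. Gou \cite{Go} treated cylindrically symmetric data with $\sigma \leq 1$. The results without symmetry that we know of concern nonlinearities with a coefficient that decays at infinity; see \cite{COW,BMS,ND}.

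Our energy conditions have the same form as those in \cite{BL}. For $0 < s_c < 2$, let $Q$ be a ground state, i.\,e., an optimizer of the Gagliardo--Nirenberg inequality that solves $\DD^2 Q + Q = |Q|^{2\sigma} Q$. For $s_c = 2$, let $Q$ be a Sobolev optimizer with $\DD^2 Q = |Q|^{2\sigma} Q$, and omit all factors with exponent $2 - s_c$ below. Given $\varkappa > 0$ and $0 \leq \vartheta < \delta$, we say that $u_0$ satisfies \textbf{condition} $\mathrm B(\varkappa, \vartheta)$ if one of the following holds.
\begin{enumerate}
\item[(i)] $E[u_0] < - \varkappa \mu_-^2 M[u_0]$. For $\mu \geq 0$ this just means $E[u_0] < 0$.
\item[(ii)] $\mu = 0$, $E[u_0] \geq 0$, and
\begin{gather*}
E[u_0]^{s_c} M[u_0]^{2-s_c} < (1 - \vartheta/\delta)^{s_c} E[Q]^{s_c} M[Q]^{2-s_c}, \\
\|\DD u_0\|_{L^2}^{s_c} \|u_0\|_{L^2}^{2-s_c} > \|\DD Q\|_{L^2}^{s_c} \|Q\|_{L^2}^{2-s_c}.
\end{gather*}
\end{enumerate}

\subsection{Blowup for Non-Radial Data}

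The first result is an analogue of Glassey's theorem.

\begin{theorem}[Blowup without Symmetry] \label{thm:nonradial}
Let $d \geq 1$, $\mu \in \R$, $s_c \leq 2$, and
$$
\sigma > \frac{14}{3d}.
$$
There is $\varkappa = \varkappa(d,\sigma) > 0$ with the following property. If $u_0 \in H^2(\R^d)$ satisfies $|x|^{2/3} u_0 \in L^2(\R^d)$ and $\mathrm B(\varkappa, \frac23)$, then the solution of \eqref{eq:bNLS} blows up in finite time.
\end{theorem}

\begin{remarks*}
1. The moment condition is weaker than finite variance. For $\mu \geq 0$, every Schwartz function of negative energy leads to blowup.

2. The range of $\sigma$ is nonempty for $1 \leq d \leq 27$. It contains the cubic equation for $5 \leq d \leq 8$, the quintic equation for $3 \leq d \leq 6$, and the energy-critical equation for $5 \leq d \leq 27$. For $d=1$, even the existence of blowup solutions appears to be new.
\end{remarks*}

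\subsection{Blowup for Radial Data and All Powers}

For radial data we need neither a moment condition nor an upper bound on $\sigma$ beyond $s_c < 2$.

\begin{theorem}[Radial Blowup for All Powers] \label{thm:radial}
Let $d \geq 2$, $\mu \in \R$, and $0 < s_c < 2$. If $u_0 \in H^2(\R^d)$ is radial and satisfies $\mathrm B(\frac{d\sigma}{8\delta}, 0)$, then the solution of \eqref{eq:bNLS} blows up in finite time.
\end{theorem}

\begin{remarks*}
1. This is \cite[Theorem 1]{BL} without the hypothesis $\sigma \leq 4$. The new cases are $d \in \{2,3,4\}$ and $4 < \sigma < \infty$.

2. For $\sigma > 4$, solutions are expected to be able to collapse on a sphere \cite{BFG}. The exterior potential energy is then no longer small compared with the kinetic energy at each fixed time, and we estimate it dynamically.
\end{remarks*}

\subsection{Failure of Blowup near the Mass-Critical Case}

Some lower bound on $\sigma$ beyond $\sigma > 4/d$ is necessary in Theorem \ref{thm:nonradial}.

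\begin{theorem}[Traveling Waves with Negative Energy] \label{thm:wave}
Let $d = 2$ and $\mu = 0$. There are $\sigma_1 > 2$ and $c \neq 0$ such that, for every $\sigma \in [2, \sigma_1]$, equation \eqref{eq:bNLS} has a global solution
$$
u(t,x) = e^{it} \phi(x - c t e_1),
$$
where $\phi \in H^4(\R^2)$ decays exponentially and $E[\phi] < 0$.
\end{theorem}

\begin{remarks*}
1. Hence \cite[Theorems 1 and 3]{BL} and \cite[Theorem 1.1]{LD} become false if radial symmetry is dropped, even for exponentially decaying data. For $d=2$, this answers the question in \cite[Remark 1.4]{LD} in the negative.

2. The profile $\phi$ consists of two distant bumps with relative phase close to $\pi/2$. Bound states of pulses with oscillating tails are known for one-dimensional fourth-order models; see \cite{BA,PA} and the asymptotic analysis of several phase differences in \cite{PQS}. The point here is that such a pair can carry momentum while at rest.
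\end{remarks*}

\subsection{Comments on the Proofs}

Let $\mu = 0$ and $E[u_0] < 0$. Formally, the virial $\PP = \Im \int \bar u \, x \cdot \nabla u$ obeys $\PP' \leq -\delta \|\DD u\|_{L^2}^2$. So the momentum $\xi$ eventually points inward on average. The group velocity $4|\xi|^2 \xi$ may still point outward on average, and this is what happens in Theorem \ref{thm:wave}. Such a discrepancy costs kinetic energy, as the identity
\begin{multline} \label{eq:symbol}
|\xi|^4 - 4 |\xi|^2 q \cdot \xi + 8 |q|^2 q \cdot \xi + 4 |q|^4 \\
= \big( |\xi|^2 - 2 q \cdot \xi - 2|q|^2 \big)^2 + 4 \big( |q|^2 |\xi|^2 - (q \cdot \xi)^2 \big) \geq 0
\end{multline}
shows. We apply an operator version of \eqref{eq:symbol} with $|q|^2 q$ essentially proportional to $x$. Then $q$ is the gradient of a weight of size $|x|^{4/3}$, and the corresponding moment of $|u|^2$ can be compared with $\PP$. When $\delta > \frac23$, the virial law pays for shrinking the length scale of this weight to zero in finite time.

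For Theorem \ref{thm:radial}, we choose a large sphere on which the traces of $u$ are controlled by $\int \|\DD u\|_{L^2}^2 \, dt$. Outside this sphere we solve a weakly nonlinear boundary value problem. The idea of converting such a space-time bound into about half a derivative of exterior regularity is borrowed from Rapha\"el's work on ring blowup for NLS \cite{Ra}. The boundary estimate is a dual form of the smoothing estimate of Kenig, Ponce and Vega \cite{KPV}.

Theorem \ref{thm:wave} follows from a Lyapunov--Schmidt reduction, as in \cite{FW}. Since uniqueness and nondegeneracy of $Q$ are not known, we keep the possibly degenerate directions among the reduced variables.

\subsection{Outlook and Future Problems}

Apart from Theorem \ref{thm:wave}, the non-radial problem remains open for $4/d \leq \sigma \leq 14/(3d)$, and we do not claim that $14/3$ is optimal. We also do not know whether Theorem \ref{thm:nonradial} holds up to the full ground state threshold $\vartheta = 0$, or without a moment condition. For the classical NLS with $0 < s_c \leq \frac12$, the moment condition was recently removed by Yang \cite{Ya} and Liu and Yang \cite{LY}. Their method uses that the mass current is proportional to the momentum density.

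\section{Preliminaries and Plan of the Paper}

For a solution $u$ of \eqref{eq:bNLS}, we abbreviate
$$
p = 2\sigma + 2, \quad M = M[u_0], \quad E = E[u_0], \quad K(t) = \|\DD u(t)\|_{L^2}^2, \quad j = \Im (\bar u \nabla u).
$$
Implicit constants may depend on $d$, $\sigma$, $\mu$ and $u_0$. By interpolation and energy conservation,
\be \label{eq:basic}
\|\nabla u\|_{L^2}^2 \leq (MK)^{1/2}, \qquad \|u\|_{H^2}^2 + \|u\|_{L^p}^p \lesssim 1 + K.
\ee
Since $H^2 \subset L^p$, we have $u \in C^1([0,T); H^{-2})$.

Let $\varphi$ be real and smooth with $\nabla^k \varphi \in L^\infty$ for $1 \leq k \leq 6$. With summation over repeated indices, the virial identity reads
\be \label{eq:virial}
\begin{aligned}
\frac{d}{dt} \int \nabla \varphi \cdot j = {} & \Re \int \Big( 4 \pt_{kl} \varphi \, \pt_{km} \bar u \, \pt_{lm} u + 2 (\mu \pt_{kl} \varphi - \pt_{kl} \DD \varphi) \pt_k \bar u \, \pt_l u - \DD^2 \varphi |\nabla u|^2 \Big) \\
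& + \frac12 \int (\DD^3 \varphi - \mu \DD^2 \varphi) |u|^2 - \frac{\sigma}{\sigma+1} \int \DD \varphi \, |u|^p .
\end{aligned}
\ee
See the proof of \cite[Lemma 3.1]{BL}, where this computation uses no symmetry. For $H^2$-solutions it is justified by mollifying in $x$. The nonlinear term passes to the limit because the Strichartz bounds of the local theory give $u \in L^1_{\rm loc}([0,T); W^{1,p})$.

Section \ref{sec:virial} collects consequences of \eqref{eq:virial}. Theorems \ref{thm:nonradial}, \ref{thm:radial} and \ref{thm:wave} are proved in Sections \ref{sec:nonradial}, \ref{sec:radial} and \ref{sec:wave}. Appendix \ref{sec:Q} contains the facts on ground states needed in Section \ref{sec:wave}.

\section{Virial and Moment Identities} \label{sec:virial}

In this section $\delta \geq 0$. Fix a smooth radial $\varphi$ with $\varphi = r^2/2$ for $r \leq 1$, $0 \leq \varphi'' \leq 1$, and $\varphi'' = 0$ for $r \geq 2$. Put $\varphi_R = R^2 \varphi(\cdot/R)$ and
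$$
\PP_R(t) = \int \nabla \varphi_R \cdot j, \qquad D(t) = 2 d \sigma E - \delta K(t) + d \sigma \mu_- \|\nabla u(t)\|_{L^2}^2 .
$$

\begin{lemma}[Localized Virial] \label{lem:PR}
For $R \geq 1$, we have $|\PP_R| \lesssim R K^{1/4}$ and
$$
\PP_R' \leq D + C R^{-2} (1 + K) + C \int_{|x| \geq R} |u|^p .
$$
\end{lemma}

\begin{proof}
We have $0 \leq \nabla^2 \varphi_R \leq \mathrm{Id}$, $|\nabla^k \varphi_R| \lesssim R^{2-k}$ for $k \geq 1$, and $\DD \varphi_R = d$ for $|x| \leq R$. The first claim follows from \eqref{eq:basic}. Up to the stated errors, the right side of \eqref{eq:virial} is at most
$$
4K + 2 \max\{\mu, 0\} \|\nabla u\|_{L^2}^2 - \frac{d\sigma}{\sigma+1} \|u\|_{L^p}^p .
$$
Now insert $\frac{1}{\sigma+1} \|u\|_{L^p}^p = K + \mu \|\nabla u\|_{L^2}^2 - 2E$.
\end{proof}

\begin{lemma}[Moments of Order $4/3$] \label{lem:moment}
Suppose $|x|^{2/3} u_0 \in L^2$. Then $\la x \ra^{2/3} u$ and $\la x \ra^{1/3} \nabla u$ are bounded in $L^2$ on compact subintervals of $[0,T)$, and $\PP(t) = \int x \cdot j$ satisfies
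\be \label{eq:P}
\PP' = 2 d \sigma E - \delta K - (\delta + 2) \mu \|\nabla u\|_{L^2}^2 \leq D .
\ee
Let $a(t,x)$ be real and smooth with $|a| + |\pt_t a| \lesssim \la x \ra^{4/3}$, $|\nabla a| \lesssim \la x \ra^{1/3}$ and $|\DD a| \lesssim 1$, locally uniformly in $t$. Then $\int a |u|^2$ is locally Lipschitz in $t$, and
\be \label{eq:mass}
\frac{d}{dt} \int a |u|^2 = \int \pt_t a \, |u|^2 + 2 \Im \int (2 \nabla a \cdot \nabla \bar u + \DD a \, \bar u) \DD u + 2 \mu \int \nabla a \cdot j .
\ee
\end{lemma}

\begin{proof}
If $a$ is bounded with bounded derivatives, \eqref{eq:mass} follows by pairing the equation with $au \in H^2$. Let $\rho_n = (\la x \ra^{-2} + n^{-1})^{-1/6}$, so that $\rho_n \uparrow \la x \ra^{1/3}$. Uniformly in $n$, we have $|\nabla \rho_n^4| \lesssim \rho_n$ and $|\DD \rho_n^4| + |\DD \rho_n^2| \lesssim 1$. Integration by parts gives
$$
\|\rho_n \nabla u\|_{L^2}^2 = - \Re \int \rho_n^2 \bar u \DD u + \frac12 \int \DD (\rho_n^2) |u|^2 \lesssim K^{1/2} \|\rho_n^2 u\|_{L^2} + 1 .
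$$
On a compact time interval, \eqref{eq:mass} with $a = \rho_n^4$ therefore yields
$$
\frac{d}{dt} \|\rho_n^2 u\|_{L^2}^2 \leq C \big( 1 + \|\rho_n^2 u\|_{L^2}^2 \big)
$$
with $C$ independent of $n$. Gronwall's lemma and monotone convergence prove the weighted bounds. In particular, $|x| |u| |\nabla u| \in L^1$.

Now integrate \eqref{eq:virial} with $\varphi_R$ in time, and do the same for \eqref{eq:mass} with $\chi(x/R) a$, where $\chi$ is a smooth cutoff. Dominated convergence as $R \to \infty$ gives both identities.
\end{proof}

\begin{lemma}[Consequences of the Energy Conditions] \label{lem:D}
The following bounds hold on $[0,T)$ with some $\eta > 0$.
\begin{enumerate}
\item[(a)] If $\delta > 0$ and $\mathrm B(\frac{d\sigma}{8\delta}, 0)$ holds, then $D \leq - \eta (1 + K)$.
\item[(b)] If $\delta > \frac23$ and $\mathrm B(\varkappa, \frac23)$ holds with a suitable $\varkappa(d,\sigma)$, then there is $s \in (0, \frac13]$ such that
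$$
D \leq - \Big( \frac23 + 3s \Big) K - \frac{\mu_-^2 M}{2s} - \eta .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that alternative (i) holds. For every $s > 0$, \eqref{eq:basic} gives
$$
D \leq 2 d \sigma E + \frac{(d\sigma)^2}{4s} \mu_-^2 M - (\delta - s) K .
$$
For (a), take $s$ slightly smaller than $\delta$. For (b), take
$$
s = \min \Big\{ \frac13, \frac14 \Big( \delta - \frac23 \Big) \Big\}, \qquad \varkappa = \frac{(d\sigma)^2 + 2}{8 s d \sigma}.
$$

Suppose next that (ii) holds. Define $K_*$ by $K_*^{s_c} M^{2-s_c} = \|\DD Q\|_{L^2}^{2s_c} M[Q]^{2-s_c}$. We recall from \cite[Section 4]{BL} that $2d\sigma E[Q] = \delta \|\DD Q\|_{L^2}^2$, and that the sharp Gagliardo--Nirenberg or Sobolev inequality gives $2 d \sigma E \geq \delta K_*$ whenever $K(t) = K_*$. Our assumptions say that $2 d \sigma E < (\delta - \vartheta) K_*$ and $K(0) > K_*$. By continuity, $K(t) > K_*$ for all $t$. Hence
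$$
D \leq - (\vartheta + \eta') K \quad \mbox{with} \quad \eta' = \delta - \vartheta - 2 d \sigma E / K_* > 0 .
$$
Since $K > K_* > 0$, both claims follow.
\end{proof}

\section{Existence of Blowup for Non-Radial Data} \label{sec:nonradial}

We start with the operator version of \eqref{eq:symbol}.

\begin{lemma}[Mass Current versus Momentum] \label{lem:sos}
Let $q : \R^d \to \R^d$ be smooth with $|\nabla^k q| \lesssim \la x \ra^{1/3 - k}$ for $k = 0,1,2$. If $u \in H^2$ and $\la x \ra^{2/3} u, \la x \ra^{1/3} \nabla u \in L^2$, then
$$
4 \Im \int (q \cdot \nabla \bar u) \DD u \leq \|\DD u\|_{L^2}^2 + 8 \int |q|^2 q \cdot j + \int \big( 4 |q|^4 + 2 \DD |q|^2 \big) |u|^2 .
$$
\end{lemma}

\begin{proof}
Pointwise, we have
\begin{align*}
\big| \DD u - 2i q \cdot \nabla u + 2 |q|^2 u \big|^2 = {} & |\DD u|^2 + 4 |q \cdot \nabla u|^2 + 4 |q|^4 |u|^2 \\
& - 4 \Im \big( (q \cdot \nabla \bar u) \DD u \big) + 8 |q|^2 q \cdot j + 4 |q|^2 \Re (\bar u \DD u),
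\end{align*}
and each term is integrable. The integral of the last term equals
$$
-4 \int |q|^2 |\nabla u|^2 + 2 \int \DD (|q|^2) |u|^2 .
$$
It remains to use $|q \cdot \nabla u| \leq |q| |\nabla u|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonradial}}

The condition on $\sigma$ means that $\delta > \frac23$. Let $s$ and $\eta$ be as in Lemma \ref{lem:D}(b), and put $\theta = \frac23 + s \leq 1$. Assume that $T = \infty$. Since $\PP' \leq -\eta$, there is a time $t_0$ with $\PP(t_0) < 0$.

\medskip
{\bf Step 1 (Choice of the Weight).} If $\mu > 0$, put $\nu = \mu$. If $\mu \leq 0$, take $\nu > 0$ small. In either case we can arrange that
\be \label{eq:nu}
\frac{(\mu - \nu)^2 M}{2s} \leq \frac{\mu_-^2 M}{2s} + \eta .
\ee
Let $A$ be the Legendre transform of the uniformly convex function $y \mapsto 2|y|^4 + \nu |y|^2$ on $\R^d$, and let $b = \nabla A$. Then $A$ is smooth and
\be \label{eq:legendre}
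(8 |b(z)|^2 + 2\nu) \, b(z) = z, \qquad A = 6 |b|^4 + \nu |b|^2, \qquad z \cdot b - A = 2|b|^4 + \nu |b|^2 .
\ee
In particular, $0 \leq A(z) \leq z \cdot b(z) \leq |z|^{4/3}$. Differentiating the first relation gives $|\nabla^k b(z)| \leq C_\nu \la z \ra^{1/3-k}$ for $k = 0,1,2$.

Let $L_0 > 0$, to be chosen later. For $t_0 \leq t < t_1 := t_0 + L_0/s$, we define
$$
L = L_0 - s(t - t_0), \qquad a = \theta L A(x/L), \qquad q = b(x/L).
$$
By \eqref{eq:legendre},
\be \label{eq:weight}
\nabla a = \theta q, \qquad \pt_t a = \theta s (2|q|^4 + \nu |q|^2), \qquad (8|q|^2 + 2\nu) q = \frac{x}{L} .
\ee
Moreover, $|\operatorname{div} q| \leq C L^{-1}$ and $|\DD |q|^2| \leq C L^{-2}$, with $C$ independent of $L$.

\medskip
{\bf Step 2 (Differential Inequality).} Put $V = \int a |u|^2$ and $W = \int |q|^4 |u|^2$. The terms that contain derivatives of $q$ satisfy
$$
2 \theta \Big| \int (\operatorname{div} q) \bar u \DD u \Big| + 2\theta \int \big| \DD |q|^2 \big| |u|^2 \leq s K + C_0 L^{-2},
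$$
where $C_0 > 0$ does not depend on $L_0$ or $t$. Thus \eqref{eq:mass}, Lemma \ref{lem:sos} and \eqref{eq:weight} give
\begin{align*}
V' \leq {} & (\theta + s) K + \frac{\theta}{L} \PP + \theta \int \big( (4 + 2s) |q|^4 + s \nu |q|^2 \big) |u|^2 \\
& + 2 \theta (\mu - \nu) \int q \cdot j + C_0 L^{-2} .
\end{align*}
Since $6\theta = 4 + 6s$, we have
$$
\frac{\theta}{L} V = \theta \int \big( (4 + 6s) |q|^4 + \theta \nu |q|^2 \big) |u|^2 .
$$
So the third term in the bound for $V'$ is at most $\frac{\theta}{L} V - sW$. For the fourth term, H\"older's inequality and \eqref{eq:basic} yield
$$
2 \theta |\mu - \nu| \Big| \int q \cdot j \Big| \leq 2 |\mu - \nu| M^{1/2} (WK)^{1/4} \leq s (W + K) + \frac{(\mu-\nu)^2 M}{2s} .
$$
The total coefficient of $K$ is $\theta + 2s = \frac23 + 3s$. We add \eqref{eq:P} and use Lemma \ref{lem:D}(b) and \eqref{eq:nu} to obtain
$$
(V + \PP)' \leq \frac{\theta}{L} (V + \PP) + \frac{C_0}{L^2} .
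$$
Because $L' = -s$ and $1 + \frac32 s = \frac32 \theta$, this can be written as
\be \label{eq:F}
F' \leq \frac{\theta}{L} F, \qquad \mbox{where} \quad F := V + \PP + \frac{3 C_0}{2L} .
\ee

\medskip
{\bf Step 3 (Conclusion).} We have $V(t_0) \leq L_0^{-1/3} \int |x|^{4/3} |u(t_0)|^2$ and $\PP(t_0) < 0$. Hence $F(t_0) < 0$ if $L_0$ is large. By \eqref{eq:F}, $F$ stays negative on $[t_0, t_1)$. Since $V \geq 0$, it follows that
$$
\PP(t) < - \frac{3C_0}{2L(t)} \to -\infty \quad \mbox{as $t \uparrow t_1$}.
$$
But $\PP$ is continuous on $[0,\infty)$ by Lemma \ref{lem:moment}. This contradiction proves Theorem \ref{thm:nonradial}. \hfill $\blacksquare$

\section{Existence of Blowup for Radial Data} \label{sec:radial}

For $\sigma > 4$, the following lemma replaces the Strauss inequality.

\begin{lemma}[Exterior Space-Time Bound] \label{lem:ext}
Let $d \geq 2$ and $\sigma > 4$, and let $u \in C([0,\infty); H^2)$ be a radial solution of \eqref{eq:bNLS}. For $t_1 > 0$, put
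$$
Y = Y(t_1) = \int_0^{t_1} (1 + K(t)) \, dt, \qquad R = Y^{2/3}.
$$
Then, uniformly for all sufficiently large $t_1$,
$$
\int_0^{t_1} \int_{|x| \geq R} |u|^p \, dx \, dt \lesssim 1 .
$$
\end{lemma}

\begin{proof}
All constants below are independent of $t_1$. We assume that $t_1$ is large and note that $t_1 \leq Y$. On $r > 1$, the function $v = r^{(d-1)/2} u$ satisfies $\|v\|_{L^2(1,\infty)} \lesssim 1$ and $\|v\|_{H^2(1,\infty)}^2 \lesssim 1 + K$. The substitution turns $\DD$ into $\pt_r^2 - \frac{(d-1)(d-3)}{4r^2}$. Hence
\be \label{eq:v}
i \pt_t v = (\pt_r^4 - \mu \pt_r^2) v + f - N,
\ee
where
$$
|f| \lesssim r^{-2} (|v| + |\pt_r v| + |\pt_r^2 v|), \qquad N = r^{-\sigma(d-1)} |v|^{2\sigma} v .
$$
We use the parameters
$$
\gamma = \frac12 - \frac1p, \qquad \beta = \frac{2\gamma + 3}{8} < \frac12, \qquad B = (Y/R)^{1/2} = Y^{1/6} .
$$

\medskip
{\bf Step 1 (Choice of a Sphere).} Let $0 < \tau < 1$. Pair the equation at time $t'$ with $u(t+\tau) - u(t)$, and use Young's inequality and \eqref{eq:basic}. This gives
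$$
\|u(t+\tau) - u(t)\|_{L^2}^2 \lesssim \int_t^{t+\tau} \big( 1 + K(t') + K(t) + K(t+\tau) \big) \, dt' .
$$
The integral of the left side over $0 < t < t_1 - \tau$ is therefore $O(\tau Y)$. We multiply by $\tau^{-1-2\beta}$ and integrate over $0 < \tau < 1$. Since $\beta < \frac12$, we obtain
$$
\int_1^\infty \Big( \|v(\cdot, r)\|_{H^\beta(0,t_1)}^2 + \|\pt_r^2 v(\cdot, r)\|_{L^2(0,t_1)}^2 \Big) \, dr \lesssim Y .
$$
So there is a Lebesgue point $r_0 \in [R/2, R]$ of the map $r \mapsto \pt_r^2 v(\cdot, r) \in L^2(0,t_1)$ at which the integrand is $O(B^2)$. Put $g = v(\cdot, r_0)$ and $h = \pt_r^2 v(\cdot, r_0)$. Indicator functions of intervals are uniformly bounded multipliers on $H^\beta(\R)$, again because $\beta < \frac12$. Thus
\be \label{eq:traces}
\| \mathbf 1_{(0,t)} g \|_{H^\beta(\R)} + \| \mathbf 1_{(0,t)} h \|_{L^2(\R)} \lesssim B \quad \mbox{for $0 \leq t \leq t_1$}.
\ee
By the Cauchy--Schwarz inequality, we also have
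\be \label{eq:f}
\int_{r_0}^\infty \|f(\cdot, r)\|_{L^2(0,t_1)} \, dr \lesssim R^{-3/2} Y^{1/2} \leq B .
\ee

\medskip
{\bf Step 2 (The Exterior Problem).} Restrict $v$, $f$, $N$ to $y = r - r_0 > 0$, and let $w$, $\tilde f$, $\tilde N$ be their odd extensions to $y \in \R$. With $\delta_0$ the Dirac mass at $y=0$, we have
\be \label{eq:w}
i \pt_t w = (\pt_y^4 - \mu \pt_y^2) w - 2 g \, \delta_0''' - 2 (h - \mu g) \, \delta_0' + \tilde f - \tilde N
\ee
in distributions. Indeed, $\pt_y^2 w$ is the odd extension of $\pt_r^2 v$ plus $2g \delta_0'$. If $\zeta(t,y)$ is a test function that is odd in $y$, then
$$
\pt_y^2 (\mathbf 1_{y > 0} \zeta) = \mathbf 1_{y>0} \, \pt_y^2 \zeta + \pt_y \zeta(t,0) \, \delta_0 .
$$
We test \eqref{eq:v} against mollifications of $\mathbf 1_{y>0} \zeta$ in $y$. The Lebesgue point property lets us pass to the limit, which gives \eqref{eq:w}. Since $w \in C([0,t_1]; L^2)$, Duhamel's formula for \eqref{eq:w} holds in $H^{-4}(\R)$.

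\medskip
{\bf Step 3 (Linear Terms).} Let $\omega(\xi) = \xi^4 + \mu \xi^2$. Fix $\xi_0 \geq 1$ such that $\omega \sim \xi^4$ and $\omega' \sim \xi^3$ for $\xi \geq \xi_0$. Let $\Pi$ be a smooth Fourier multiplier that vanishes for $|\xi| \leq \xi_0$ and equals one for $|\xi| \geq 2\xi_0$. By mass conservation, $\|(1 - \Pi) w\|_{L^p} \lesssim 1$.

We estimate the linear contributions to $\Pi w(t)$ in $H^\gamma(\R) \subset L^p(\R)$. Since $\gamma < \frac12$, the initial datum contributes $\|w(0)\|_{H^\gamma} \lesssim \|u_0\|_{H^1}$. For a function $k$ of time and $\alpha \geq 0$, the change of variables $\xi \mapsto \omega(\xi)$ and Plancherel's theorem give
\be \label{eq:smoothing}
\int_{|\xi| \geq \xi_0} |\xi|^{3 + 8\alpha} \Big| \int_0^t e^{it' \omega(\xi)} k(t') \, dt' \Big|^2 d\xi \lesssim \| \mathbf 1_{(0,t)} k \|_{H^\alpha(\R)}^2 .
\ee
The term $g \delta_0'''$ requires the weight $|\xi|^{2\gamma + 6} = |\xi|^{3 + 8\beta}$. The term $(h - \mu g) \delta_0'$ requires $|\xi|^{2\gamma + 2} \leq |\xi|^3$. By \eqref{eq:traces}, both contribute $O(B)$. So does $\tilde f$, by Minkowski's inequality in $y$, \eqref{eq:smoothing} with $\alpha = 0$, and \eqref{eq:f}.

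\medskip
{\bf Step 4 (Nonlinear Term and Conclusion).} Since $\omega'''' = 24$, van der Corput's lemma bounds the kernel of $e^{-it\omega(-i\pt_y)}$ by $C|t|^{-1/4}$. By interpolation, this operator maps $L^{p'}$ to $L^p$ with norm $O(|t|^{-\gamma/2})$. Furthermore, $\|\tilde N\|_{L^{p'}} \lesssim R^{-\sigma} \|w\|_{L^p}^{2\sigma+1}$ and $\int_0^{t_1} t^{-\gamma/2} dt \lesssim Y$. Hence the continuous function $m(t) = \sup_{t' \leq t} \|w(t')\|_{L^p}$ satisfies $m(0) \leq CB$ and
$$
m(t) \leq C B + C Y R^{-\sigma} m(t)^{2\sigma+1} \quad \mbox{for $0 \leq t \leq t_1$}.
$$
Now $Y R^{-\sigma} B^{2\sigma} = Y^{1 - \sigma/3} \to 0$ as $t_1 \to \infty$. A continuity argument gives $m(t_1) \leq 2CB$ for large $t_1$. Therefore
$$
\int_0^{t_1} \int_{|x| \geq R} |u|^p \lesssim Y R^{-\sigma} B^{2\sigma + 2} = Y^{(4 - \sigma)/3} \leq 1,
$$
as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:radial}}

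Assume that $T = \infty$, and define $Y$ and $R$ as in Lemma \ref{lem:ext}. Then
$$
\int_0^{t_1} \int_{|x| \geq R} |u|^p = o(Y) \quad \mbox{as $t_1 \to \infty$}.
$$
For $\sigma > 4$ this follows from the lemma. For $\sigma \leq 4$ it follows as in \cite{BL} from the Strauss inequality $|x|^{d-1} |u(x)|^2 \lesssim \|u\|_{L^2} \|\nabla u\|_{L^2}$, which bounds the inner integral by $C R^{-\sigma} (1 + K)$.

We integrate Lemma \ref{lem:PR} over $[0,t_1]$, with $R$ fixed, and use Lemma \ref{lem:D}(a). For all large $t_1$, we get
$$
\frac{\eta}{2} Y \leq |\PP_R(0)| + |\PP_R(t_1)| \lesssim R \, (1 + K(t_1))^{1/4} = Y^{2/3} \, Y'(t_1)^{1/4} .
$$
Thus $Y' \gtrsim Y^{4/3}$ for all large times. This is impossible for a positive function that is finite on $(0,\infty)$, and Theorem \ref{thm:radial} follows. \hfill $\blacksquare$

\section{Traveling Waves with Negative Energy} \label{sec:wave}

In this section $d = 2$, $\mu = 0$, and all functions are even in $x_2$. We write
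$$
\LL = \DD^2 + 1, \quad \la f, g \ra = \Re \int f \bar g, \quad \|\phi\|^2 = \la \LL \phi, \phi \ra, \quad P[\phi] = \Im \int \bar \phi \, \pt_1 \phi .
$$
For small $|c|$, consider the following functionals on $H^2 \setminus \{0\}$, which are homogeneous of degree zero:
\be \label{eq:J}
\JJ_{c,\sigma}[\phi] = \log \big( \|\phi\|^2 - c P[\phi] \big) - 2 \log \|\phi\|_{L^{2\sigma+2}}, \qquad \JJ = \JJ_{0,2} .
\ee
A suitable positive multiple of any critical point of $\JJ_{c,\sigma}$ solves
$$
\LL \phi + i c \, \pt_1 \phi = |\phi|^{2\sigma} \phi,
$$
and then $e^{it} \phi(x - cte_1)$ solves \eqref{eq:bNLS}. Such a profile lies in $H^4$. It decays exponentially, because the Green's function of $\LL + ic\pt_1$ does and $|\phi|^{2\sigma} \to 0$ at infinity. For this solution $\PP' = cP[\phi]$, so \eqref{eq:P} gives
\be \label{eq:poho}
4 \sigma E[\phi] = c P[\phi] + (2\sigma - 4) \|\DD \phi\|_{L^2}^2 .
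\ee
It thus suffices to find a critical point at which the right side of \eqref{eq:poho} is negative.

\subsection{Proof of Theorem \ref{thm:wave}}

We use the set $\GG$ of ground states, the number $\lambda = e^{i\pi/4}$ and the tail coefficient $m(\cdot)$ from Appendix \ref{sec:Q}.

\medskip
{\bf Step 1 (One-Bump Profiles).} Fix a real radial $z_0 \in C_c^\infty$ with $z_0 \neq 0$ and $\hat z_0 \geq 0$. By Lemma \ref{lem:Q}(a), both $\la Q, z_0 \ra$ and $\la \pt_1 Q, \pt_1 z_0 \ra$ are positive on $\GG$. Let $\GG_0 = \{ Q / \la Q, z_0 \ra : Q \in \GG \}$.

For $q \in \GG_0$, the Hessian $\JJ''[q]$ is nonnegative, and it is a compact perturbation of a positive multiple of $\LL$. Since $\GG_0$ is compact, the unit vectors in all the kernels form a compact set. We can therefore choose real radial $z_1, \dots, z_n \in C_c^\infty$, with $z_0, \dots, z_n$ linearly independent, such that no nonzero real radial kernel element is orthogonal to all of $z_0, \dots, z_n$. Put $z_{n+1} = i z_0$ and $z_{n+2} = \pt_1 z_0$. By Lemma \ref{lem:Q}(b), for all $q$ near $\GG_0$,
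\be \label{eq:coercive}
\JJ''[q](h,h) \gtrsim \|h\|^2 \quad \mbox{if $\la h, z_l \ra = 0$ for $0 \leq l \leq n+2$}.
\ee
By the implicit function theorem, the set
$$
\MM = \big\{ q \mbox{ real, radial and near } \GG_0 : \la q, z_0 \ra = 1, \ \JJ'[q] \in \operatorname{span}(z_0, \dots, z_n) \big\}
$$
is a smooth manifold with local coordinates $\la q, z_1 \ra, \dots, \la q, z_n \ra$. We work in a small compact neighborhood $\MM_0$ of $\GG_0$ in $\MM$. All constants below are uniform on $\MM_0$.

For $q \in \MM_0$, we have
\be \label{eq:g}
g := \LL q = \Lambda q^5 + \tfrac12 \|q\|^2 \JJ'[q], \qquad \Lambda = \|q\|^2 \Big/ \int q^6 .
\ee
The last term in $g$ is smooth and has fixed compact support. The kernel of $\LL^{-1}$ is $O(e^{-|x|/\sqrt2})$, and $q \to 0$ at infinity uniformly on $\MM_0$. The usual weighted iteration thus gives $|q| \lesssim e^{-3|x|/5}$. Then \eqref{eq:green} yields
\be \label{eq:decay}
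|q| + |\nabla q| \lesssim \la x \ra^{-1/2} e^{-|x|/\sqrt2}, \qquad |g| + |\nabla g| \lesssim e^{-3|x|} .
\ee
By \eqref{eq:g} and \eqref{eq:decay}, $m(g)$ is a $C^1$ function of $q$. By Lemma \ref{lem:Q}(c), it has a continuous logarithm on the compact set $\GG_0$, and hence on a neighborhood. After shrinking $\MM_0$, we obtain a real $C^1$ function
$$
\beta(q) = \arg \big( i \lambda^{-1/2} m(g)^2 \big) \quad \mbox{on $\MM_0$}.
$$

The minimum of $\JJ$ on $\MM_0$ is attained exactly on $\GG_0$. By Sard's theorem, there are arbitrarily small $\alpha > 0$ for which
$$
\NN = \{ q \in \MM_0 : \JJ[q] \leq \min \JJ + \alpha \}
$$
is a compact manifold with boundary in the interior of $\MM_0$, and the gradient of $\JJ|_{\MM}$ points strictly outward on $\pt \NN$. The number $\varrho = \sup_{\NN} \|\JJ'[q]\|_{H^1}$ tends to zero with $\alpha$.

\medskip
{\bf Step 2 (Interaction of Two Bumps).} For a large integer $k$, put
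$$
L_k = 2\sqrt2 \pi k, \qquad \eps = L_k^{-1/2} e^{-L_k/\sqrt2}, \qquad c = -\eps^2 .
$$
Let $2 \leq \sigma \leq 2 + \eps^3$ and $\JJ_* = \JJ_{c,\sigma}$. The symbol $o(\cdot)$ refers to $k \to \infty$, uniformly in all other parameters. For $q \in \NN$ and $\theta, \psi \in [\frac\pi4, \frac{3\pi}4]$, we define
\begin{gather*}
L = L_k + \sqrt2 \, (\beta(q) + \psi), \\
(\TT h)(x) = e^{i\theta/2} h(x - \tfrac L2 e_1) + e^{-i\theta/2} \, \overline{h(-x - \tfrac L2 e_1)} .
\end{gather*}
The real-linear map $\TT$ takes values in $X = \{ \phi \in H^2 : \phi(-x) = \overline{\phi(x)} \}$. Our approximate solution is $U = \TT q$.

Let $\Gamma = g * g$ and $H = g * q = \LL^{-1} \Gamma$. Both are radial, and $m(\Gamma) = m(g)^2$. From \eqref{eq:green} and \eqref{eq:bessel} we get
\be \label{eq:H}
H(L) = \eps \|q\|^2 B(q) \big( e^{-\psi} \cos \psi + o(1) \big) \quad \mbox{in $C^2$ with respect to $\psi$},
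\ee
where $B$ is positive and continuous on $\MM_0$.

By \eqref{eq:decay}, we have $(|q| + |\nabla q|)(x + Le_1) \lesssim \eps e^{|x|}$. Expanding the powers of $U$, we find
\begin{align*}
\|U\|^2 & = 2 \|q\|^2 + 2 \cos\theta \, H(L), \\
\int |U|^6 & = 2 \int q^6 + 12 \cos \theta \int q(x)^5 q(x + Le_1) \, dx + O(\eps^2).
\end{align*}
By \eqref{eq:g}, the last integral equals $H(L)/\Lambda + O(\varrho \eps)$. These expansions can be differentiated once in $\theta$ or $L$ with the same errors. For $\pt \in \{ \pt_\theta, \pt_\psi \}$ we conclude that
\be \label{eq:dJU}
\pt \JJ[U] = \eps B(q) \, \pt W + O(\varrho \eps) + o(\eps), \qquad W := - e^{-\psi} \cos\theta \cos\psi .
\ee
The same bounds give
\be \label{eq:error}
\JJ'[U] = \tfrac12 \TT \JJ'[q] + O(\eps), \qquad \JJ_*'[U] = \JJ'[U] + O(\eps^2) \quad \mbox{in $H^{-2}$}.
\ee

\medskip
{\bf Step 3 (Reduction).} Put $Z_l = \TT z_l$ and $X_0 = \{ h \in X : \la h, Z_l \ra = 0 \mbox{ for all } l \}$. We claim that $\JJ_*''[U]$ is uniformly coercive on $X_0$ for large $k$.

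To see this, take $h_k \in X_0$ with $\|h_k\| = 1$. Along a subsequence, the parameters $q, \theta, \psi$ converge and $e^{-i\theta/2} h_k(\cdot + \frac L2 e_1)$ converges weakly to some $h$, which is orthogonal to all $z_l$. By symmetry, $r_k = h_k - \TT h$ tends weakly to zero around both bumps. Hence
\begin{gather*}
1 = 2\|h\|^2 + \|r_k\|^2 + o(1), \\
\JJ_*''[U](h_k, h_k) = \JJ''[q](h,h) + \|q\|^{-2} \|r_k\|^2 + o(1),
\end{gather*}
and the claim follows from \eqref{eq:coercive}.

The functional $\JJ_*$ is uniformly $C^3$ near $U$, and its gradient preserves the symmetry that defines $X$. By \eqref{eq:error} and the implicit function theorem, there is a unique small $w \in X_0$ such that
$$
\JJ_*'[U + w] = \sum_l \nu_l Z_l \quad \mbox{for some $\nu_l \in \R$}.
$$
It is $C^1$ in $(q, \theta, \psi)$, and we have $\|w\| \lesssim \eps$ and $|\nu_l| \lesssim \varrho + \eps$. Let $\pt$ be the derivative with respect to any of these parameters. Differentiating the orthogonality conditions gives
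\be \label{eq:dw}
\la Z_l, \pt w \ra = - \la \pt Z_l, w \ra = O(\eps).
\ee

Define $\Phi(q,\theta,\psi) = \JJ_*[U + w]$. At a critical point of $\Phi$, the sum $\sum \nu_l Z_l$ annihilates the $n+2$ derivatives of $U + w$. By homogeneity, it also annihilates $U + w$. Note that
$$
\pt_\theta U = \tfrac12 \TT (iq), \qquad \pt_\psi U = - \tfrac{1}{\sqrt2} \TT (\pt_1 q).
$$
The pairing between $\operatorname{span}(z_0, \dots, z_{n+2})$ and $T_q \MM \oplus \operatorname{span}(q, iq, \pt_1 q)$ is nondegenerate. By \eqref{eq:dw}, all $\nu_l$ must then vanish if $k$ is large. So critical points of $\Phi$ give critical points of $\JJ_*$.

We now compute the gradient of $\Phi$. The invariances of $\JJ$ imply $\JJ''[q](iq) = i \JJ'[q]$ and $\JJ''[q] \pt_1 q = \pt_1 \JJ'[q]$. For $\pt \in \{\pt_\theta, \pt_\psi\}$ it follows that $\JJ''[U] \pt U = O(\varrho) + o(1)$ in $H^{-2}$. Together with \eqref{eq:dJU}--\eqref{eq:dw}, this yields
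\be \label{eq:dPhi}
\begin{aligned}
\pt \Phi & = \pt \JJ[U] + \JJ''[U](\pt U, w) + \sum_l \nu_l \la Z_l, \pt w \ra + O(\eps^2) \\
& = \eps \big( B(q) \, \pt W + O(\varrho) + o(1) \big).
\end{aligned}
\ee
For the derivative along $\MM$, \eqref{eq:error} and \eqref{eq:dw} give
\be \label{eq:dPhiq}
\nabla_q \Phi = \nabla (\JJ|_\MM) + o(1).
\ee
The dependence of $L$ on $q$ contributes only $O(\eps)$ here, by \eqref{eq:dPhi}.

\medskip
{\bf Step 4 (A Critical Point).} Write $\theta = \frac\pi2 + y_1 + y_2$ and $\psi = \frac\pi2 + y_1 - y_2$. Then
$$
W = e^{-\pi/2} (y_2^2 - y_1^2) + O(|y|^3).
$$
Fix $\tau \in (0, \frac\pi8)$ so small that, on the boundary of $[-\tau,\tau]^2$, we have $y_1 \pt_{y_1} W < 0$ where $|y_1| = \tau$, and $y_2 \pt_{y_2} W > 0$ where $|y_2| = \tau$. Next choose $\alpha$, and hence $\varrho$, small. Finally take $k$ large.

Consider the block $\NN \times [-\tau,\tau]^2$ with a product metric. By \eqref{eq:dPhi} and \eqref{eq:dPhiq}, the field $-\nabla \Phi$ points strictly outward on the two faces $y_1 = \pm\tau$, and strictly inward on all other faces.

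We apply Wa\.zewski's argument. Suppose that $\Phi$ has no critical point in the block, and replace $-\nabla \Phi$ by a uniformly close smooth field. Along its flow $\Phi$ decreases at a uniform rate, so every trajectory leaves the block. It does so through $y_1 = \pm\tau$, and the exit point depends continuously on the initial point by transversality. On a segment $\{q\} \times [-\tau,\tau] \times \{0\}$, the sign of $y_1$ at the exit point is then continuous and takes both values. This is impossible. Hence $\Phi$ has a critical point in the block.

\medskip
{\bf Step 5 (Momentum and Conclusion).} Let $S = q * q = \LL^{-1} H$. A direct computation gives
$$
P[U] = -2 \sin\theta \, S'(L).
$$
From $\LL (x \cdot \nabla H) = x \cdot \nabla \Gamma + 4\Gamma - 4H$ we obtain
$$
4 S = - r H'(r) + \LL^{-1} (x \cdot \nabla \Gamma + 4\Gamma).
$$
By \eqref{eq:green}, this implies $4S'(L) = - L H''(L) + O(\eps)$. Since $(e^{-\psi} \cos\psi)'' = 2 e^{-\psi} \sin\psi$, formula \eqref{eq:H} shows that $H''(L) \gtrsim \eps$. For large $k$ we therefore have
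$$
P[U + w] = \tfrac12 L \sin\theta \, H''(L) + O(\eps) \gtrsim L_k \eps .
$$
Recall that $c = -\eps^2$ and $0 \leq \sigma - 2 \leq \eps^3$. At the critical point from Step 4, we conclude that
$$
c P[U+w] + (2\sigma - 4) \|\DD (U + w)\|_{L^2}^2 \leq (C - C^{-1} L_k) \, \eps^3 < 0
$$
if $k$ is large. Fix such a $k$ and put $\sigma_1 = 2 + \eps^3$. In view of \eqref{eq:poho}, this proves Theorem \ref{thm:wave}. \hfill $\blacksquare$

\appendix

\section{Ground States in Two Dimensions} \label{sec:Q}

\subsection{Tails of Radial Functions}

Let $\lambda = e^{i\pi/4}$, and let $\mathrm I_0$ and $\mathrm K_0$ be the modified Bessel functions. Since $(|\xi|^4 + 1)^{-1} = - \Im (|\xi|^2 + \lambda^2)^{-1}$, the kernel of $\LL^{-1}$ on $\R^2$ is $- \frac{1}{2\pi} \Im \mathrm K_0(\lambda |x|)$. We recall that
\be \label{eq:bessel}
\pt_r^l \, \mathrm K_0(\lambda r) = (-\lambda)^l \sqrt{\frac{\pi}{2\lambda r}} \, e^{-\lambda r} \big( 1 + O(r^{-1}) \big) \quad \mbox{as $r \to \infty$}.
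\ee
For real, radial and continuous $g$ with $|g| \lesssim e^{-2|x|}$, define
$$
m(g) = \int g(y) \, \mathrm I_0(\lambda |y|) \, dy = \int g(y) e^{\lambda y_1} \, dy .
$$
Averaging the kernel over circles gives
\be \label{eq:green}
\begin{aligned}
(\LL^{-1} g)(r) = {} & - \frac{1}{2\pi} \Im \big( m(g) \mathrm K_0(\lambda r) \big) \\
& + \frac{1}{2\pi} \Im \int_{|y| > r} \big( \mathrm K_0(\lambda r) \mathrm I_0(\lambda |y|) - \mathrm I_0(\lambda r) \mathrm K_0(\lambda |y|) \big) g(y) \, dy .
\end{aligned}
\ee
For $r \geq 1$, the kernel in the second line is $O(e^{(|y| - r)/\sqrt2})$. That line and its first two derivatives are $O(e^{-r})$.

\subsection{Properties of Minimizers}

Consider the functional $\JJ$ from \eqref{eq:J} on all of $H^2(\R^2; \C) \setminus \{0\}$. Let $\GG$ be the set of its real radial minimizers that satisfy $\LL Q = Q^5$ and $Q(0) > 0$. Optimizing over dilations shows that the minimizers of $\JJ$ are the suitably dilated Gagliardo--Nirenberg optimizers. They are smooth and decay exponentially. By \cite[Proposition A.2]{BL}, there is a real radial one with $Q(0) > 0$, so $\GG \neq \emptyset$.

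We use the Fourier rearrangement $u^\sharp$, whose Fourier transform is the symmetric-decreasing rearrangement $|\hat u|^*$. By \cite[Lemma A.1]{BL}, we have
$$
\|u^\sharp\|_{L^2} = \|u\|_{L^2}, \qquad \|u^\sharp\|_{L^6} \geq \|u\|_{L^6}, \qquad \|\DD u^\sharp\|_{L^2} \leq \|\DD u\|_{L^2}
$$
for $u \in H^2 \cap L^1$, and equality in the last bound forces $|\hat u| = |\hat u|^*$. Part (a) below is essentially contained in the work of Lenzmann and Sok \cite{LS}. The use of positivity in Fourier space in part (b) follows an idea of Albert \cite{Al}.

\begin{lemma} \label{lem:Q}
The following statements hold.
\begin{enumerate}
\item[(a)] The set $\GG$ is compact in $H^4$, and $\hat Q > 0$ for $Q \in \GG$. Every real radial minimizer is a multiple of an element of $\GG$.
\item[(b)] For $Q \in \GG$, every element of $\ker \JJ''[Q]$ is the sum of a real radial function and an element of $\operatorname{span}_\R(iQ, \pt_1 Q, \pt_2 Q)$.
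\item[(c)] The function $Q \mapsto m(Q^5)$ does not vanish on $\GG$ and has a continuous logarithm.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $Q$ is a minimizer, then so is $Q^\sharp$, and $|\hat Q| = |\hat Q|^*$. By the equation for $Q^\sharp$, the function $(1 + |\xi|^4) |\hat Q|$ is a positive multiple of the fivefold convolution of $|\hat Q|$. The ball $\{ |\hat Q| > 0 \}$ thus equals its own dilate by the factor five, so it is $\R^2$. If $Q$ is real and radial, then $\hat Q$ is real and continuous, and hence has one sign. Finally, $\|Q\|$ is constant on $\GG$. Compactness follows from $Q = \LL^{-1} Q^5$ and the compact embedding $H^2_{\rm rad} \subset L^{10}$.

(b) Let $L_+ = \LL - 5Q^4$ and $L_- = \LL - Q^4$. If $h_1 + i h_2$ lies in the kernel, then $L_- h_2 = 0$ and $L_+ h_1 \in \R Q^5$. As $L_+ Q = -4Q^5$, it suffices to describe $\ker L_\pm$.

In Fourier space, multiplication by $Q^4$ is convolution with a positive, radially nonincreasing function $\kappa$. Since $\kappa$ is real analytic and not constant, it is strictly decreasing. The equation $(1 + |\xi|^4) \hat h = \kappa * \hat h$ has the positive solution $\hat Q$. The Perron--Frobenius theorem, applied to the associated compact symmetric operator, gives $\ker L_- = \R Q$.

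Next, fix a unit vector $e$, and let $\eta'$ be the reflection of $\eta$ across $e^\perp$. For functions that are odd under this reflection, $L_+ h = 0$ becomes an integral equation on $\{ \xi \cdot e > 0 \}$. Its kernel $5(\kappa(\xi - \eta) - \kappa(\xi - \eta'))$ is positive, and $(\xi \cdot e) \hat Q$ is a positive solution. So every such odd element of $\ker L_+$ is a multiple of $e \cdot \nabla Q$. If $h \in \ker L_+$ is orthogonal to $\pt_1 Q$ and $\pt_2 Q$, all its odd parts therefore vanish. This means that $h$ is radial.

(c) Suppose that $m(Q^5) = 0$. For $\rho \geq 1$, formula \eqref{eq:green} then gives
$$
\sup_{r \geq \rho} |Q| \leq C \Big( \int_{|y| \geq \rho} e^{|y|/\sqrt2} Q^4 \, dy \Big) \sup_{r \geq \rho} |Q| .
$$
Thus $Q$ vanishes for large $r$, and so identically by ODE uniqueness. This is absurd.

Next, $Q$ and $Q'$ have no common zero $r_0 > 0$. Otherwise $Q_1 = \mathbf 1_{|x| < r_0} Q$ would belong to $H^2$ and satisfy $0 < \|Q_1\|^2 = \int Q_1^6 < \int Q^6$. This would give $\JJ[Q_1] < \JJ[Q]$.

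Consequently, $\Omega_r(Q) = Q'(r) + \bar\lambda Q(r)$, $r \geq 0$, is a continuous family of maps $\GG \to \C \setminus \{0\}$. The map $\Omega_0(Q) = \bar\lambda Q(0)$ has a continuous logarithm. By homotopy lifting, so does every $\Omega_r$. By \eqref{eq:bessel} and \eqref{eq:green}, the quotient $\Omega_r(Q) / \mathrm K_0(\lambda r)$ converges to a fixed nonzero multiple of $m(Q^5)$ as $r \to \infty$, uniformly on $\GG$. Hence $m(Q^5)$ has a continuous logarithm too.
\end{proof}

\end{document}
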